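\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Eff}{\overline{\mathrm{Eff}}}
\newcommand{\Pic}{\mathrm{Pic}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
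\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Non-polyhedral cones on moduli of K3 surfaces]{Non-polyhedral pseudoeffective cones on moduli spaces of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all sufficiently large $d$, the cone of pseudoeffective divisors on the moduli space $\cF_{2d}$ of quasi-polarized K3 surfaces has uncountably many extremal rays. In particular it is not polyhedral, and the effective cone is not closed. In each dimension $n\ge5$, the same holds for all but finitely many orthogonal modular varieties whose lattice splits off two hyperbolic planes. The proof rests on a general criterion for varieties whose Picard number is large compared with their dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic question about the cone of pseudoeffective divisors of a moduli space is whether finitely many rays span it. For moduli spaces of pointed curves the answer is often negative, see \cite{CC14,Mul21,CLTU23}. The proofs start from explicit geometry: they exhibit infinitely many rigid divisors, or they control a face of the cone through a test curve or a map to a surface. No such geometry is in sight for the moduli space $\cF_{2d}$ of quasi-polarized K3 surfaces of large degree $2d$, which is of general type \cite{GHS07}.

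Let $\Eff(\cF_{2d})$ be the closure of the effective cone in $\Pic_\RR(\cF_{2d})$. Most of what is known about it concerns Noether--Lefschetz divisors. They span the rational Picard group \cite{BLMM17}. Their components generate a rational polyhedral cone \cite{BM19}, which can be computed \cite{BBFW24}. Barros, Flapan and Zuffetti \cite{BFZ25} showed that many of these components are extremal in $\Eff(\cF_{2d})$; see \cite{BHK26} for related work on cubic fourfolds. Whether $\Eff(\cF_{2d})$ itself is polyhedral is a question that grew out of \cite{Pet15,BM19}, and it is recorded as open in \cite[Section 1.3]{BFZ25}. We answer it for all but finitely many $d$.

\begin{theorem}\label{thm:K3}
There is an integer $d_0$ such that the following holds for all $d\ge d_0$.
\begin{enumerate}
\item The cone $\Eff(\cF_{2d})$ has uncountably many extremal rays.
\item So does $\Eff(\overline{\cF}_{2d})$, for every normal projective $\QQ$-factorial compactification $\overline{\cF}_{2d}$ that dominates the Baily--Borel compactification.
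\end{enumerate}
\end{theorem}

\subsection{The general setting}
For an even lattice $\Lambda$ of signature $(2,n)$, let $\cD_\Lambda$ be its type IV domain and let $\widetilde{\mathrm O}^+(\Lambda)$ be the group of isometries that preserve $\cD_\Lambda$ and act trivially on $D(\Lambda)=\Lambda^\vee/\Lambda$. Put $\cF_\Lambda=\cD_\Lambda/\widetilde{\mathrm O}^+(\Lambda)$. The lattice $U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus\langle-2d\rangle$ gives $\cF_{2d}$, so Theorem~\ref{thm:K3} is a special case of the following result.

\begin{theorem}\label{thm:general}
Let $n\ge5$. With finitely many exceptions up to isometry, if $\Lambda$ is an even lattice of signature $(2,n)$ that splits off $U^{\oplus2}$, then $\Eff(\cF_\Lambda)$ has uncountably many extremal rays. The same holds for every normal projective $\QQ$-factorial compactification $\overline{\cF}_\Lambda$ dominating the Baily--Borel compactification $\cF_\Lambda^{BB}$.
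\end{theorem}

\begin{remark}
The proof is by contradiction and does not exhibit the rays. We have not computed $d_0$, and the argument does not cover $n=3,4$.
\end{remark}

\subsection{Application to effective cones and cones of Heegner divisors}
Only countably many rays contain a nonzero rational class, so Theorem~\ref{thm:general} says more than non-polyhedrality.

\begin{corollary}\label{cor:main}
Let $\Lambda$ satisfy the conclusion of Theorem~\ref{thm:general}.
\begin{enumerate}
\item Uncountably many extremal rays of $\Eff(\cF_\Lambda)$ lie in the closed movable cone and contain no nonzero effective $\RR$-divisor class. In particular, the effective cone is not closed.
\item The components of Heegner divisors span a proper subcone of $\Eff(\cF_\Lambda)$.
\item None of the compactifications $\overline{\cF}_\Lambda$ is a Mori dream space.
\end{enumerate}
\end{corollary}

\subsection{Strategy to deduce non-polyhedrality}
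The main step is a criterion that has nothing to do with modular varieties. We call a divisor class \emph{movable} if, for every prime divisor $E$, it is a limit of classes of effective divisors not containing $E$.

\begin{theorem}\label{thm:criterion}
For all $n\ge2$ and $\delta>0$ there is an $N_0$ with the following property. Let $Y$ be a normal complex projective variety of dimension $n$ such that $\mathrm{Cl}(Y)\otimes\RR$ has finite dimension $N\ge N_0$. Let $H$ be an ample $\QQ$-Cartier divisor and put $\deg E=(E\cdot H^{n-1})/H^n$. Suppose that
\[
E+N^{1-\delta}\deg(E)\,H
\]
is movable for all prime divisors $E$, with at most $N/2$ exceptions. Then the pseudoeffective cone $\Eff(Y)\subset\mathrm{Cl}(Y)\otimes\RR$ has uncountably many extremal rays.
\end{theorem}

\begin{example}
One cannot replace $N^{1-\delta}$ by $7N$. Blow up $s$ points on a horizontal line $C$ of $\mathbb P^1\times\mathbb P^1$, let $E_i$ be the exceptional curves, and let $C'$ be a vertical line. The effective cone of this $\mathbb C^*$-surface is spanned by its negative curves $E_i$, $C'-E_i$ and $C-\sum E_i$. The class $H=C+sC'-\frac12\sum E_i$ is ample with $H^2=7s/4$, and $E+7s\deg(E)H$ is nef for every curve $E$.
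\end{example}

\subsection*{Walking in the dual cone}
Suppose that the extremal rays can be listed as $E_1,E_2,\dots$. We move a point $x$ of the dual cone by steps of definite size, while keeping each number $x(E_i)$ away from zero. A convergent walk of this kind has its limit in the interior, which is absurd.

The model is the case of surfaces, where negative curves cut out an acute-angled hyperbolic polyhedron. Restrictions on such polyhedra have been applied to cones of curves by Nikulin \cite{Nik00}; see also \cite{FPP26} for fibred surfaces and \cite{Rai22} for the thinness of Coxeter polytopes. In higher dimension we replace acuteness by the supermodularity of the volume, and we pass to the dual cone by a Legendre transform, following Lehmann and Xiao \cite{LX16}. Few walls can be close to $x$, so a typical step hardly changes the distance to any of them (Proposition~\ref{prop:steps}).

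The main difficulty is to make these small changes summable over infinitely many steps. The cone may look like a product near $x$, and a step may bring us closer to the boundary in some factors only. We bound the number of factors independently of $N$ (Lemma~\ref{lem:ready}), and we choose the directions of motion by a rule that spares the factors left behind (Lemma~\ref{lem:flag}).

\subsection*{Moving divisors by Hecke correspondences}
To apply Theorem~\ref{thm:criterion} we must control \emph{every} prime divisor on $\cF_\Lambda$. Heegner divisors are moved by Poincar\'e series, as in \cite{Loo03}. For the others we use a linear relation between Hecke operators on the Picard group. It is a form of the multiplicative symmetry of Borcherds products found by Heim and Murase \cite{HM15}. A monodromy argument in the spirit of Edixhoven and Yafaev \cite{EY03} shows that the Hecke translates of a non-Heegner divisor rarely share components. This makes the divisor nearly movable (Proposition~\ref{prop:nonHeegner}).

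\section{Preliminaries}

\subsection{Cones and volumes}
Let $Y$, $H$ and $\deg$ be as in Theorem~\ref{thm:criterion}; for now we assume only that $V=\mathrm{Cl}(Y)\otimes\RR$ has finite dimension $N$. Put $\cC=\Eff(Y)$. For a prime divisor $E$, let $\cM_E$ be the closed convex cone spanned by all other prime divisors. The movable cone is $\cM=\bigcap_E\cM_E$.

\begin{lemma}\label{lem:cones}
\begin{enumerate}
\item The class $H$ is interior to $\cM$, and $\deg>0$ on $\cC\setminus\{0\}$.
\item Every extremal ray of $\cC$ other than $\RR_{\ge0}E$ lies in $\cM_E$. So an extremal ray is either movable or spanned by a prime divisor.
\item If $Y'\to Y$ is a birational morphism with $Y'$ normal and projective, then pushforward maps $\Eff(Y')$ onto $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any Weil divisor $A$, the sheaf $\mathcal O(A+mH)$ is globally generated for large divisible $m$. Hence $H$ is interior to $\cM$. Next fix a finite projection $Y\to\mathbb P^n$ given by a multiple of $H$. Every prime divisor is contained in the pullback of its image. So there is a constant $C$ such that, for every effective $A$, the strict transform of $A$ on any $Y'$ is dominated by the pullback of $C\deg(A)H$.

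Suppose that effective classes $A_j$ converge to a class $A$ of degree zero, and take $Y'$ smooth. The strict transforms tend to zero numerically. Since $\Pic_\RR(Y')$ has finite dimension, $\Pic^0(Y')=0$, and so $A=0$. This proves (1). For arbitrary $A\in\cC$ and $Y'$, the strict transforms have bounded degree on $Y'$. By (1) for $Y'$ a subsequence converges, which proves (3). Finally, (1) shows that $\cM_E+\RR_{\ge0}E$ is closed, hence equal to $\cC$. This gives (2).
\end{proof}

For a rational class $D$ put $\vol(D)=\limsup n!\,h^0(mD)/m^n$, over divisible $m$. If $D$ is interior to $\cC$, its sections form a graded linear series containing an ample series. The volume is then a limit, and it is approximated by the self-intersections of the moving parts, see \cite[Sections 2.3 and 3]{LM09} and \cite{FKL16}. The Khovanskii--Teissier inequalities for the moving parts show that $\vol^{1/n}$ is superadditive on such classes and that
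\begin{equation}\label{eq:KT}
\vol(D)\le\deg(D)^n\vol(H).
\end{equation}
We call $A,B\in\cC$ \emph{coprime} if one of them is movable, or if they lie on distinct extremal rays.

\begin{lemma}\label{lem:volume}
The volume extends to a continuous log-concave function on $V$. It is homogeneous of degree $n$ and positive exactly on the interior of $\cC$. Moreover:
\begin{enumerate}
\item If $A,B$ are coprime and $D\in V$, then
\[
\vol(D+A+B)+\vol(D)\ge\vol(D+A)+\vol(D+B).
\]
\item If $D$ is interior to $\cC$ and $D\notin\cM_E$, then $\vol(D-tE)=\vol(D)$ for some $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A,B$ are effective divisors without common component, then $H^0(D+A)$ and $H^0(D+B)$ intersect in $H^0(D)$ inside $H^0(D+A+B)$. So $h^0$ satisfies the inequality in (1). Apply this to multiples of $D-tH$, of an effective divisor of class $cH-D$, and of a general divisor of class $tH$, where $0<t<c$. We obtain
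\[
0\le\vol(D)-\vol(D-tH)\le\bigl(c^n-(c-t)^n\bigr)H^n.
\]
As $\vol$ is monotone and $H$ is interior to $\cC$, it follows that $\vol$ is locally Lipschitz on rational classes. This gives the first assertions.

By continuity, (1) holds when $B$ is a multiple of a prime divisor $E$ and $A\in\cM_E$. For fixed $A$, the set of $B$ for which it holds for all $D$ is closed under sums and limits. Together with Lemma~\ref{lem:cones}(2), this proves (1). In (2), there is a $t>0$ such that every effective divisor with class near $D$ contains $tE$, since otherwise $D\in\cM_E$. The equality follows for rational classes near $D$, and then for $D$.
\end{proof}

\subsection{The dual cone}
Let $\cK\subset V^*$ be the open cone of functionals that are positive on $\cC\setminus\{0\}$. To $x\in\cK$ we attach two symmetric convex bodies in $V^*$:
\[
\Omega_x=\{v:|v(A)|\le x(A)\ \ \forall A\in\cC\}\ \subset\ B_x=\{v:|v(M)|\le x(M)\ \ \forall M\in\cM\}.
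\]
Let $\|v\|_x$ be the norm with unit ball $B_x$. The dual norm on $V$ is
\[
\|A\|_x=\min\{x(M_1)+x(M_2): A=M_1-M_2,\ M_1,M_2\in\cM\},
\]
and $\|M\|_x=x(M)$ for $M\in\cM$. For a subspace $S\subset V^*$ we put
\begin{equation}\label{eq:restricted}
\|A\|_{x,S}=\max_{v\in B_x\cap S}v(A)=\min_{A'\in S^\perp}\|A+A'\|_x.
\end{equation}
If $y\le Cx$ on $\cM$, then $B_y\subset CB_x$ and $\|A\|_{y,S}\le C\|A\|_{x,S}$.

Define
\[
F(x)=\min_D\bigl(x(D)-\log\vol(D)\bigr),
\]
where $D$ runs through the interior of $\cC$. The minimum exists by \eqref{eq:KT} and Lemma~\ref{lem:volume}. We fix a minimizer $D_x$. Homogeneity gives $x(D_x)=n$ and $F(tx)=F(x)+n\log t$. Clearly $F(y)\ge F(x)$ if $y\ge x$ on $\cC$. For $x=n\deg$ we may take $D_x=H$, by \eqref{eq:KT}. The first two parts of the next lemma are versions of Siu's inequality; compare \cite{LX16}.

\begin{lemma}\label{lem:legendre}
Let $x,y\in\cK$ and $M\in\cM$.
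\begin{enumerate}
\item $D_x\in\cM$, and $\vol(D_x+tM)\ge(1+t\,x(M))\vol(D_x)$ for all $t\in\RR$.
\item $y(M)\le y(D_x)\,x(M)$.
\item If $x\pm v\in\cK$, then $F(x+v)+F(x-v)\le2F(x)-\frac12\|v\|_x^2$.
\item Let $e$ be a multiple of a prime divisor with $x(e)=1$ and $\|e\|_x\le\tau$. Then $e+16\tau^2D_x\in\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=D_x$. Minimality means that
\begin{equation}\label{eq:support}
\vol(D+A)\le \exp(x(A))\vol(D)\qquad\text{for all }A\in V.
\end{equation}
(1) Taking $A=-tE$ and using Lemma~\ref{lem:volume}(2), we get $D\in\cM$. The function $t\mapsto\vol(D+tM)$ is convex by Lemma~\ref{lem:volume}(1). By \eqref{eq:support}, its only possible supporting slope at $0$ is $x(M)\vol(D)$.

(2) By (1), $D-tM\in\cC$ whenever $t\,x(M)<1$. Now apply $y$.

(3) Normalize $x(M)=1$ and put $t=-v(M)/2$. We have $|t|\le\frac12$, so $\log(1+t)\ge t-t^2$. Testing $F(x+v)$ on $D+tM$ and using (1), we find
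\[
F(x+v)\le F(x)+v(D)+t\,v(M)+t^2=F(x)+v(D)-\tfrac14v(M)^2.
\]
Add the same inequality for $-v$ and maximize over $M$.

(4) Write $e=M_1-M_2$ with $x(M_1)+x(M_2)\le\tau$, and note that $\tau\ge1$. Put $g(t)=\log\vol(D+te)-\log\vol(D)$. The class $D+te$ is the midpoint of $D+2tM_1$ and $D-2tM_2$. So (1), log-concavity and \eqref{eq:support} give
\[
t-2\tau^2t^2\le g(t)\le t\qquad\text{for }0\le t\le1/(4\tau).
\]
For $t_0=1/(16\tau^2)$ we get $g(2t_0)>g(t_0)$. By concavity, $g(t)<g(t_0)$ for all $t<t_0$. If $E$ is the prime divisor in question, Lemma~\ref{lem:volume}(2) now gives $D+t_0e\in\cM_E$. This class also lies in $\cM_{E'}$ for $E'\ne E$, because $D$ and $e$ do.
\end{proof}

\subsection{Convex bodies and matrices}
We write $|Q|$ for the Lebesgue measure of a convex body $Q$ in its linear span. Let $Q\subset\RR^k$ be a symmetric convex body. We use the following standard facts, see \cite{AGM15}.
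\begin{enumerate}
\item[(C1)] Marginals and convolutions of log-concave functions are log-concave (Pr\'ekopa). In particular, if a linear form $A$ is bounded by $a$ on $Q$ and $0<b\le a$, then $|Q\cap\{|A|\le b\}|\ge(b/a)|Q|$.
\item[(C2)] $|Q|\,|Q^\circ|\le\omega_k^2$, where $Q^\circ$ is the polar body and $\omega_k$ is the volume of the unit ball (Blaschke--Santal\'o).
\item[(C3)] For an orthogonal projection $\pr$ with kernel $Z$, one has $|Q|\le|\pr Q|\,|Q\cap Z|\le2^k|Q|$ (Rogers--Shephard).
\item[(C4)] If $Q$ is an ellipsoid on which $|A|\le s$, then the proportion of $Q$ where $|A|>t$ is at most $2\exp(-kt^2/2s^2)$.
\end{enumerate}

The next lemma combines Alon's rank bound \cite{Alo09} with the classical tensor power bound for spherical codes.

\begin{lemma}\label{lem:matrix}
Let $1/N\le\theta\le1/10$, and let $(a_{ij})$ be a real $m\times m$ matrix of rank at most $N$ with $a_{ii}=1$. Suppose either that $|a_{ij}|\le\theta$ for $i\ne j$, or that the matrix is positive semidefinite and $a_{ij}\le\theta$ for $i\ne j$. Then $\log m\le(48N\theta^2+3)\log N$.
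\end{lemma}

\begin{proof}
Put $l=\lfloor24N\theta^2\rfloor+1\le N$. The matrix $(a_{ij}^l)$ has trace $m$ and rank at most $\binom{N+l-1}{l}\le(6N/l)^l$. The squared trace of a matrix is at most its rank times the sum of its squared entries. Hence $m^{-2}\sum a_{ij}^{2l}\ge(l/6N)^l$. On the other hand,
\[
\sum|a_{ij}|^{2l+1}\le2(m+m^2\theta^{2l+1}).
\]
In the semidefinite case this holds because $\sum a_{ij}^{2l+1}\ge0$, by Schur's product theorem. If $m\ge\theta^{-2l-1}$, the power mean inequality gives $(l/6N)^{1/2}\le2\theta$, contrary to the choice of $l$. So $m<\theta^{-2l-1}\le N^{2l+1}$.
\end{proof}

\subsection{Heegner divisors}\label{sec:Heegner}
Let $\Lambda=U^{\oplus2}\oplus\Lambda_0$ be even of signature $(2,n)$ with $n\ge5$, and let $q(v)=\langle v,v\rangle/2$. Put $\Gamma=\widetilde{\mathrm O}^+(\Lambda)$ and $\Delta=\#D(\Lambda)$. The variety $\cF_\Lambda$ is $\QQ$-factorial, and its complement in $Y=\cF_\Lambda^{BB}$ has dimension one. Thus $\mathrm{Cl}(Y)\otimes\RR=\Pic_\RR(\cF_\Lambda)$ and $\Eff(Y)=\Eff(\cF_\Lambda)$. We take for $H$ the Hodge class $\lambda$, and we identify $\QQ$-divisors on $\cF_\Lambda$ with their pullbacks under $\pi\colon\cD_\Lambda\to\cF_\Lambda$.

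For $\mu\in D(\Lambda)$ and $0<m\in\ZZ-q(\mu)$, the Heegner divisor $H_{-m,\mu}$ is the sum of the hypersurfaces $v^\perp\subset\cD_\Lambda$ over all $v\in\mu+\Lambda$ with $q(v)=-m$. Keeping only the vectors that are primitive in $\Lambda^\vee$ gives $P_{-m,\mu}$. These vectors form one $\Gamma$-orbit \cite[Lemma 4.3]{BM19}, so $P_{-m,\mu}$ is supported on one prime divisor. We call all other prime divisors \emph{non-Heegner}. The Heegner divisors span $\Pic_\RR(\cF_\Lambda)$, and $N-1$ is the dimension of the space of cusp forms of weight $1+n/2$ for the dual Weil representation \cite{Bru02a,BLMM17}.

\begin{lemma}\label{lem:arith}
Fix $n$ and let $\Delta\to\infty$. Then $N\sim n\Delta/48$, and the number of pairs $(m,\mu)$ with $m\le1/100$ is asymptotic to $\Delta/100$. Moreover $\deg P_{-m,\mu}\ge c_n\,m^{n/2}\Delta^{-1/2}$, where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
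Let $m_\mu\in(0,1]$ represent $-q(\mu)$ modulo $\ZZ$. The group $D(\Lambda)$ has at most $n-2$ generators. So for $j\ge1$ the Gauss sum $\sum_\mu\exp(2\pi ijq(\mu))$ has squared modulus at most $\Delta\cdot\#D(\Lambda)[j]\le j^{n-2}\Delta$. By Weyl's criterion the $m_\mu$ become equidistributed, which gives the count of pairs. The same bound shows that the Gauss sum terms in the dimension formula of \cite{Bru02b} are bounded, so that formula reads
\[
N=\sum_{\mu\in D(\Lambda)/\pm1}\Bigl(\frac{n+12}{24}-m_\mu\Bigr)+O_n(1)\sim\frac{n\Delta}{48}.
\]

By \cite[Theorem I]{Kud03} and \cite{BK01}, $\deg H_{-m,\mu}$ is a positive constant depending on $n$ times $m^{n/2}\Delta^{-1/2}\prod_p\delta_p$. Here $\delta_p$ is the $p$-adic density of solutions of $q(v)=-m$ in $\mu+\Lambda$. By M\"obius inversion \cite[Lemma 4.2]{BM19}, the same formula holds for $P_{-m,\mu}$ with the densities of primitive solutions. A vector is primitive at $p$ if its component in $U^{\oplus2}$ is nonzero modulo $p$. The form $U^{\oplus2}$ takes each value in $\mathbb F_p$ on at least $p^3-p$ nonzero vectors. By Hensel's lemma, the primitive densities are therefore at least $1-p^{-2}$.
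\end{proof}

\section{Extremal rays of $\Eff(Y)$}\label{sec:criterion}

In this section we prove Theorem~\ref{thm:criterion}. We assume its hypotheses, with $\delta\le1/2$ as we may. We suppose that \textbf{$\cC$ has at most countably many extremal rays}, and we seek a contradiction. Throughout, $N$ is sufficiently large in terms of $n$ and $\delta$, and implied constants depend only on $n$ and $\delta$. Put
\[
\beta=\delta/20,\qquad\eta=N^{-\beta},\qquad\ell=N^{4\beta},\qquad\bar w=\lceil N^{1-10\beta}\rceil.
\]

Let $S_0\subset V^*$ be the annihilator of the prime divisors excluded in the hypothesis, so that $\dim S_0\ge N/2$. Let $E_i$, $i\in I\subset\mathbb N$, be generators of the extremal rays that are not spanned by an excluded divisor. For $x\in\cK$ we write $e_i=e_i(x)=E_i/x(E_i)$. Since $\cC$ is spanned by its extremal rays, a vector $v\in S_0$ lies in $\Omega_x$ if and only if $|v(e_i)|\le1$ for all $i\in I$.

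We call $x\in\cK$ \emph{$w$-regular} if there is an $M\in\cM$ with $x(M)\le w$ such that $M+e_i\in\cM$ for all $i\in I$. By hypothesis and Lemma~\ref{lem:cones}(2), the point $n\deg$ is $N^{1-20\beta}$-regular. If $x$ is $w$-regular, then
\begin{equation}\label{eq:sparse}
\sum_{i\in I}\max\{|v(e_i)|-1,0\}\le4w\qquad\text{for all }v\in B_x.
\end{equation}
Indeed, let $I'\subset I$ be finite. For each prime divisor $E$, at most one $e_i$ lies outside $\cM_E$. So $M+\sum_{I'}e_i$ is movable, and hence $|\sum_{I'}v(e_i)|\le\#I'+2w$. Applying this separately to the positive and the negative terms gives \eqref{eq:sparse}. In particular $\|e_i\|_x\le1+4w$.

\subsection{Admissible steps}
We first extract from the volume a quadratic form that plays the role of the intersection form on a surface.

\begin{lemma}\label{lem:ellipsoid}
Let $x\in\cK$ and let $S\subset V^*$ be a subspace of dimension $k$. There is a positive definite form $\Sigma$ on $V$ with $\Sigma(e_i,e_j)\le1$ for $i\ne j$, whose dual ellipsoid $\cE=\{v:v(A)^2\le\Sigma(A,A)\ \forall A\in V\}$ satisfies
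\[
\cE\subset B_x\qquad\text{and}\qquad|\cE\cap S|\ge(64n)^{-k/2}\,|\Omega_x\cap S|.
\]
\end{lemma}

\begin{proof}
Fix a scalar product $(\cdot,\cdot)$ on $V$. For $\sigma>0$, let $f_\sigma$ be the convolution of $\vol$ with a smooth log-concave probability density supported in $\{A:\sigma H\pm A\in\cC\}$. Then $f_\sigma$ is smooth and log-concave, and $f_\sigma(D)\le\vol(D+\sigma H)$. By Lemma~\ref{lem:volume}(1), $\Hess f_\sigma(A,B)\ge0$ for coprime $A,B$. Put
\[
g_\sigma(D)=\log f_\sigma(D)-\tfrac\sigma2(D,D),\qquad F_\sigma(y)=\min_D\bigl(y(D)-g_\sigma(D)\bigr).
\]
The function $F_\sigma$ is smooth and strictly concave. Its Hessian at $y$ is inverse to the Hessian of $g_\sigma$ at the minimizer $D$. Uniformly for $y\in x+\frac12\Omega_x$, as $\sigma\to0$ we have
\[
F(x)-n\log2+\tfrac\sigma2(D,D)-o(1)\le F_\sigma(y)\le F(x)+\tfrac n2+o(1).
\]
The lower bound uses $y\ge x/2$ on $\cC$, and the upper bound comes from testing on $D_x$. So for small $\sigma$, the oscillation of $F_\sigma$ on $x+\frac12\Omega_x$ is at most $2n$, and $\sigma D=o(1)$.

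Let $Q=\Omega_x\cap S$. By concavity, the gradient of $F_\sigma|_{x+S}$ maps $x+\frac14Q$ injectively into $8nQ^\circ$. By the change of variables formula and (C2), there is a point $y\in x+\frac14Q$ at which
\begin{equation}\label{eq:det}
\det\bigl(-\Hess F_\sigma|_S\bigr)\le(32n)^k|Q^\circ|/|Q|\le(32n)^k\omega_k^2/|Q|^2.
\end{equation}
Let $D$ be the minimizer for this $y$, and put $\Sigma=-\frac12\Hess g_\sigma(D)$. The volume bound for $\cE\cap S$ is \eqref{eq:det}. The differential of $\log f_\sigma$ at $D$ is $y'=y+\sigma(D,\cdot)=y+o(1)$, and $y\le\frac54x$ on $\cC$. So for small $\sigma$ and all coprime $A,B$,
\[
2\Sigma(A,B)\le y'(A)y'(B)+\sigma(A,B)\le2x(A)x(B).
\]
Taking $(A,B)=(e_i,e_j)$ gives $\Sigma(e_i,e_j)\le1$. Taking $A=B\in\cM$ gives $\cE\subset B_x$.
\end{proof}

For $x\in\cK$ and a subspace $S\subset S_0$, let $J(x,S)\subset I$ consist of
\begin{itemize}
\item all $i$ with $\|e_i\|_x\ge\ell$, which we think of as the walls close to $x$, and
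\item the least $i$ with $\|e_i\|_{x,S}>\eta$, if there is one.
\end{itemize}
The set of \emph{admissible steps} is the symmetric convex set
\[
\cA(x,S)=\bigl\{v\in S\cap\tfrac12\Omega_x:\ |v(e_i)|\le\eta\text{ for all }i\in J(x,S)\bigr\}.
\]

\begin{proposition}\label{prop:steps}
There is a constant $c=c(n,\delta)\in(0,1)$ such that, if $x$ is $\bar w$-regular and $S\subset S_0$ has dimension $k\ge N/\log N$, then $|\cA(x,S)|\ge c^k\,|B_x\cap S|$.
\end{proposition}

\begin{proof}
We have $|v(e_i)|\le N$ on $B_x$. So by (C1), imposing $|v(e_i)|\le\eta$ for $O(N^{1-5\beta})$ indices $i$ on a symmetric convex body in $B_x\cap S$ multiplies its volume by at least $\exp(-o(k))$. We call such sets of indices \emph{negligible}.

\emph{Step 1.} Put $t=1+1/\beta$. We claim that every symmetric convex body $Q\subset B_x\cap S$ of dimension $k$ satisfies
\begin{equation}\label{eq:borell}
|Q\cap\tfrac12\Omega_x|\ge(8t)^{-k}|Q|.
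\end{equation}
Let $v$ be uniformly distributed in $Q$, and let $p_i$ be the probability that $|v(e_i)|>2$. By \eqref{eq:sparse}, $\sum p_i\le4\bar w$. So the indices with $p_i>N^{-5\beta}$ form a negligible set. The tail function of $|v(e_i)|$ is log-concave by (C1), so $|v(e_i)|>2t$ has probability at most $p_i^t$. The sum of $p_i^t$ over the remaining indices is at most $4\bar wN^{-5}\le\frac12$. Hence $|Q\cap2t\,\Omega_x|\ge2^{-k}|Q|$. Scaling this set by $1/(4t)$ gives \eqref{eq:borell}.

\emph{Step 2.} We claim that $\log\#J(x,S)=O(N^{1-8\beta}\log N)$. Take $m$ indices with $\|e_i\|_x\ge\ell$, and choose $v_i\in B_x$ with $v_i(e_i)=\ell$. By \eqref{eq:sparse}, for each $i$ there are at most $4\bar w$ indices $j$ with $|v_i(e_j)|>2$. So we can select at least $m/(8\bar w+1)$ of the indices such that $|v_i(e_j)|\le2$ for all selected $i\ne j$. Now apply Lemma~\ref{lem:matrix} to the matrix $(v_i(e_j)/\ell)$, with $\theta=2/\ell$.

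\emph{Step 3.} Take $\Sigma$ and $\cE$ from Lemma~\ref{lem:ellipsoid}, and put $s_i=\Sigma(e_i,e_i)^{1/2}$. For any set of $\bar w$ indices, \eqref{eq:sparse} shows that all signed sums $\sum\pm e_i$ have $\Sigma$-norm at most $5\bar w$. Averaging over the signs gives $\sum s_i^2\le25\bar w^2$. Hence fewer than $\bar w$ indices have $s_i>5\sqrt{\bar w}$, and they form a negligible set.

Let $v$ be uniformly distributed in $\cE\cap S$. We use (C4) to bound the probability that $|v(e_i)|>\eta$ for one of the other indices $i\in J(x,S)$.

If $s_i\le N^{2\beta}$, the probability for $i$ is at most $2\exp(-N^{1-6\beta}/2\log N)$. By Step 2, the sum over these indices is $o(1)$.

Next let $N^{2\beta}\le s\le5\sqrt{\bar w}$, and consider the indices with $s\le s_i\le2s$. Lemma~\ref{lem:matrix} applies to the Gram matrix of the vectors $e_i/s_i$, with $\theta=s^{-2}$. So there are at most $\exp(O(N^{1-4\beta}s^{-2}\log N))$ such indices. For each of them the probability is at most $2\exp(-N^{1-2\beta}s^{-2}/8\log N)$. Since $N^{1-2\beta}s^{-2}\ge N^{8\beta}/50$, the sum over all dyadic ranges is again $o(1)$.

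It follows that $Q=\{v\in\cE\cap S:|v(e_i)|\le\eta\ \forall i\in J(x,S)\}$ has volume at least $2^{-k}|\cE\cap S|$. We have $Q\cap\frac12\Omega_x\subset\cA(x,S)$. Apply \eqref{eq:borell} to $Q$, then Lemma~\ref{lem:ellipsoid}, then \eqref{eq:borell} to $B_x\cap S$. This proves the proposition with $c^{-1}=16\sqrt n\,(8t)^2$.
\end{proof}

We can now fix the remaining constants, which depend only on $n$ and $\delta$:
\[
\rho=\frac1{8n},\qquad r=\Bigl\lfloor8n\Bigl(\frac{3n}{c\rho}\Bigr)^2\Bigr\rfloor+1,\qquad\alpha=\min\Bigl\{\frac\beta4,\frac1{20nr}\Bigr\}.
\]

\subsection{Tame walks}
A \emph{walk} is a finite or infinite sequence $x_0,x_1,\dots$ in $\cK$, together with subspaces $R_t\subset S_0$, such that $v_t=x_{t+1}-x_t\in\cA(x_t,R_t)$. It is a walk \emph{in $S$} if every $R_t$ is contained in $S$. Note that $\frac12x_t\le x_{t+1}\le\frac32x_t$ on $\cC$. The walk is \emph{$K$-tame} if
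\begin{equation}\label{eq:tame}
\sum_{t\ge j}\|A\|_{x_t,R_t}^\alpha\le K\|A\|_{x_j}^\alpha\qquad\text{for all $j$ and all }A\in V.
\end{equation}
For a walk in $S$, \eqref{eq:restricted} allows us to replace $\|A\|_{x_j}$ by $\|A\|_{x_j,S}$ on the right. Tameness implies $\sum_{t\ge j}|v_t(A)|\le K^{1/\alpha}\|A\|_{x_j}$. So an infinite tame walk converges in $V^*$, and
\begin{equation}\label{eq:confine}
x_t\le(1+K^{1/\alpha})\,x_j\quad\text{on }\cM\qquad\text{for all }t\ge j.
\end{equation}

\begin{lemma}\label{lem:tame}
Let $K\le N^{\alpha\beta}$ and $\ell^2\le w\le\bar w$, and put $\Theta=1+K^{1/\alpha}$. Consider a $K$-tame walk starting at a $w$-regular point.
\begin{enumerate}
\item Every point of the walk is $600n\Theta^2w$-regular.
\item If the walk is infinite, its limit lies in $\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove the following claim.
\begin{enumerate}
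\item[$(*)$] If $\|E_i\|_{x_j}\le Nx_j(E_i)$, and $|v_s(E_i)|\le\eta\,x_s(E_i)$ for $j\le s<t$, then $|x_t(E_i)-x_j(E_i)|\le\frac12x_j(E_i)$.
\end{enumerate}
Normalize $x_j(E_i)=1$. By induction on $t$, we have $|v_s(E_i)|\le2\eta$ for $j\le s<t$. Hence
\[
\sum_{j\le s<t}|v_s(E_i)|\le(2\eta)^{1-\alpha}\sum_{s\ge j}\|E_i\|^\alpha_{x_s,R_s}\le(2\eta)^{1-\alpha}KN^\alpha\le\tfrac12,
\]
as claimed.

(1) Let $M$ witness the regularity of $x_0$. Fix $t$, and put $M'=2M+16(6\Theta\ell)^2D_{x_t}$. By \eqref{eq:confine}, $x_t(M')\le600n\Theta^2w$. We show that $M'+e_i(x_t)\in\cM$ for each $i\in I$. This is clear if $E_i$ is movable. Otherwise $E_i$ is a multiple of a prime divisor. Put $\tau_s=\|e_i(x_s)\|_{x_s}$. If $\tau_t\le6\Theta\ell$, we are done by Lemma~\ref{lem:legendre}(4).

Suppose that $\tau_t>6\Theta\ell$. Let $j$ be minimal such that $\tau_s\ge\ell$ for $j\le s\le t$. Then $i\in J(x_s,R_s)$ for $j\le s<t$. If $j=0$, then $\tau_j\le1+4w$, and if $j>0$, then $\tau_j\le3\tau_{j-1}<3\ell$. In both cases $(*)$ gives $x_t(E_i)\ge\frac12x_j(E_i)$. If $j>0$, this and \eqref{eq:confine} would give $\tau_t\le6\Theta\ell$. So $j=0$. Then $2M+e_i(x_t)$ lies on the segment from $2M$ to $2M+2e_i(x_0)$, and is movable.

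(2) Let $x_\infty$ be the limit. It agrees with $x_0$ on the excluded divisors, so it suffices to prove $x_\infty(E_i)>0$ for all $i\in I$. We argue by induction on $i$. By \eqref{eq:tame}, $\|E_{i'}\|_{x_t,R_t}\to0$ for every $i'$. By the inductive hypothesis, for large $t$ we therefore have $\|e_{i'}(x_t)\|_{x_t,R_t}\le\eta$ for all $i'<i$. For such $t$, either the same inequality holds for $i$, or $i\in J(x_t,R_t)$. In both cases $|v_t(E_i)|\le\eta\,x_t(E_i)$. By (1) and \eqref{eq:sparse}, $\|e_i(x_j)\|_{x_j}\le N$ for all $j$. So $(*)$ applies for large $j$, and $x_\infty(E_i)>0$.
\end{proof}

\subsection{Shrinking the bodies $B_x$}
Put
\[
k_0=\dim S_0,\qquad k_a=\Bigl\lfloor\frac{k_{a-1}}{4r}\Bigr\rfloor\quad(1\le a\le r),\qquad w_a=N^{1-20\beta+9\beta a/r}\quad(0\le a\le r).
\]
By a \emph{chain} we mean subspaces $S_0\supset S_1\supset\dots\supset S_a$ with $\dim S_b=k_b$. Given a chain, we call a point $z$ \emph{$a$-ready} if, for some $b$ with $1\le b\le a$, there is a walk in $S_b$ of at most $r$ steps from $z$ to a point $y$ with
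\begin{equation}\label{eq:ready}
|B_y\cap S_{b-1}|\le\rho^{k_{b-1}}\,|B_z\cap S_{b-1}|.
\end{equation}
Thus moving in the small space $S_b$ shrinks the body in the much larger space $S_{b-1}$. By definition, no point is $0$-ready.

\begin{lemma}\label{lem:ready}
For any chain $S_0\supset\dots\supset S_r$, every $w_r$-regular point $z$ is $r$-ready.
\end{lemma}

\begin{proof}
Suppose not, and put $G(y)=F(z+y)+y(D_z)$ for $y\in\cK$. Then
\begin{equation}\label{eq:G}
G(y)\ge F(z)+y(D_z)\ge F(z),\qquad G(z)\le F(z)+2n.
\end{equation}
We construct points $y_r=z,y_{r-1},\dots,y_0$ such that $y_{b-1}-y_b\in\cA(y_b,S_{b-1})$ and $G$ drops by at least $\frac14(c\rho/3n)^2$ at each step. By the choice of $r$, this contradicts \eqref{eq:G}.

Suppose that $y=y_b$ has been constructed, with $b\ge1$. It is reached from $z$ by a walk in $S_b$, so \eqref{eq:ready} fails. Since $2^{-r}z\le y\le2^rz$ on $\cC$, the point $y$ is $4^rw_r$-regular, hence $\bar w$-regular. Proposition~\ref{prop:steps} gives
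\[
|\cA(y,S_{b-1})|>(c\rho)^{k_{b-1}}|B_z\cap S_{b-1}|.
\]
So some $v\in\cA(y,S_{b-1})$ has $\|v\|_z\ge c\rho$. From $G(y)\le G(z)$ and \eqref{eq:G} we get $y(D_z)\le2n$. By Lemma~\ref{lem:legendre}(2), $z+y\le3nz$ on $\cM$, and so $\|v\|_{z+y}\ge c\rho/3n$. By Lemma~\ref{lem:legendre}(3), one of $y\pm v$ can be taken as $y_{b-1}$.
\end{proof}

The next lemma turns shrinking into summability. Let $Q$ be a symmetric convex body in a $k$-dimensional space $S$. Let $W=(0=W_0\subset\dots\subset W_k=S^*)$ be a complete flag. For $A\in S^*$ put
\[
d_b(A)=\max_{v\in Q\cap W_b^\perp}v(A),\qquad h_{Q,W}(A)=\sum_{b=0}^{k-1}d_b(A)^\alpha.
\]
Thus $d_b(A)$ is the distance from $A$ to $W_b$ in the norm dual to $Q$. It is nonincreasing in $b$.

\begin{lemma}\label{lem:flag}
Let $1\le m<k/2$ and $\kappa=(2k)^{-1-1/\alpha}$. Let $Q'\subset Q$ be a symmetric convex body such that $|\pr Q'|<(\kappa/k)^k|\pr Q|$ for every linear surjection $\pr\colon S\to\RR^{k-2m}$. Then there is a complete flag $W'$ such that
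\[
h_{Q',W'}(A)\le h_{Q,W}(A)-\tfrac m2\,d_{k-m}(A)^\alpha\qquad\text{for all }A\in S^*.
\]
\end{lemma}

\begin{proof}
Let $\nu'\le\nu$ be the norms on $S^*$ dual to $Q'$ and $Q$. By John's theorem there is a Euclidean norm between $\nu$ and $\sqrt k\,\nu$. Let $u_1,\dots,u_k$ be an orthonormal basis adapted to $W$. Then $\nu(u_j)\le1$ and $\sum|a_j|\le k\,\nu(\sum a_ju_j)$.

Go through the basis in order. \emph{Keep} $u_j$ if its $\nu'$-distance to the span of the previously kept vectors exceeds $\kappa$, and \emph{discard} it otherwise. At least $2m$ vectors are discarded. Indeed, otherwise let $\pr$ be given by the first $l=k-2m$ kept vectors. Then $\pr Q\subset[-1,1]^l$. By duality, $\pr Q'$ contains the columns of a triangular matrix with diagonal entries at least $\kappa$. So $|\pr Q'|\ge(2\kappa)^l/l!$, against the hypothesis.

Let $j_1<j_2<\dots$ be the kept indices, and put $j_b=k+1$ once they are exhausted. Let $j_*$ be the first discarded index. Let $W'_b$ be spanned by the first $b$ kept vectors as long as there are enough of them, and complete this to a flag. Write $d_b'$ for the distances defined by $(Q',W')$. We claim that
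\begin{equation}\label{eq:flag}
d'_b(A)\le d_{j_{b+1}-1}(A)+2k\kappa\,d_{j_*-1}(A)\qquad(0\le b<k).
\end{equation}
If $b<j_*-1$, then $W'_b=W_b$ and $j_{b+1}=b+1$, so this is clear. Otherwise both sides depend only on $A$ modulo $W_{j_*-1}$, and we may assume $\nu(A)=d_{j_*-1}(A)$. Let $A'\in W_{j_{b+1}-1}$ be $\nu$-closest to $A$, so that $\nu(A')\le2\nu(A)$. Each $u_j$ with $j<j_{b+1}$ has $\nu'$-distance at most $\kappa$ from $W'_b$. Hence $A'$ has $\nu'$-distance at most $2k\kappa\,\nu(A)$ from $W_b'$, which proves \eqref{eq:flag}.

Raise \eqref{eq:flag} to the power $\alpha$ and sum over $b$. Since $k(2k\kappa)^\alpha=\frac12$, we obtain
\[
h_{Q',W'}\le\sum_{j\text{ kept}}d_{j-1}^\alpha+\tfrac12d_{j_*-1}^\alpha\le h_{Q,W}-\tfrac12\sum_{j\text{ discarded}}d_{j-1}^\alpha.
\]
At least $m$ discarded indices satisfy $j\le k-m$, and for them $d_{j-1}\ge d_{k-m}$.
\end{proof}

\subsection{Non-polyhedrality via tame walks}

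\begin{proposition}\label{prop:induction}
There are numbers $K_0,\dots,K_r\le(\log N)^{O(1)}$ with the following property. For $0\le a\le r$ and any chain $S_0\supset\dots\supset S_a$, every $w_a$-regular point is the start of a finite $K_a$-tame walk in $S_a$ that ends at an $a$-ready point.
\end{proposition}

\begin{proof}
For $a=r$, the walk with no steps will do, by Lemma~\ref{lem:ready}. Assume the statement for some $a\ge1$. Fix a chain ending at $S=S_{a-1}$ and a $w_{a-1}$-regular point $z_0$. Put
\[
k=k_{a-1},\qquad m=\lfloor k/2r\rfloor,\qquad C=\exp(10nr),
\]
so that $2k/m\le5r$ and $C^\alpha\le2$. Let $\kappa$ be as in Lemma~\ref{lem:flag}, and let $T=O(\log N)$ be the least integer with $2^T>kC/\kappa$.

\emph{Construction.} The walk is divided into \emph{epochs}, and each epoch into $T$ \emph{rounds}. Let $z_i$ be the first point of epoch $i$, and put
\[
Q_i=S\cap B_{z_0}\cap\dots\cap B_{z_i}.
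\]
Epoch $i$ comes with a complete flag $W^i$ in $S^*$. It will be a walk in the $m$-dimensional space $S^i=(W^i_{k-m})^\perp\subset S$. The flag $W^0$ is arbitrary, and $W^{i+1}$ is obtained from $W^i$ by applying Lemma~\ref{lem:flag} to $Q_{i+1}\subset Q_i$.

A round of epoch $i$ starting at a point $z$ proceeds as follows.
\begin{enumerate}
\item[(i)] Choose $S_a\subset S^i$ of dimension $k_a$ that annihilates $D_z$, as well as $D_{z''}$ for the starting points $z''$ of all earlier rounds of this epoch. This is possible because $m-T\ge k_a$.
\item[(ii)] Use the inductive hypothesis to walk in $S_a$ from $z$ to an $a$-ready point $z'$.
\item[(iii)] If $z'$ is $(a-1)$-ready, stop the whole construction. Otherwise \eqref{eq:ready} can be achieved from $z'$ with $b=a$. Append the corresponding walk of at most $r$ steps in $S_a$.
\end{enumerate}
By (i) and Lemma~\ref{lem:legendre}(2), every later point $y$ of the same epoch, including its endpoint, satisfies
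\begin{equation}\label{eq:epoch}
y\le nz\quad\text{on }\cM.
\end{equation}
We verify, by induction along the construction, that Lemma~\ref{lem:flag} and the inductive hypothesis apply where we use them. We then show that the construction stops.

\emph{Step 1: a round shrinks all projections.} Let $\pr$ be a projection of $S$ whose kernel $Z$ has dimension $2m$. Consider a completed round from $z$ through $z'$ to $y$. Since $B_y\supset2^{-r}B_{z'}$, we have $|B_y\cap Z|\ge2^{-k}|B_{z'}\cap Z|$. By (C3), \eqref{eq:ready} and \eqref{eq:epoch},
\begin{equation}\label{eq:proj}
|\pr(B_y\cap S)|\le(4\rho)^k|\pr(B_{z'}\cap S)|\le2^{-k}|\pr(B_z\cap S)|.
\end{equation}

\emph{Step 2: summability over the epochs.} We show by induction on $t$ that $z_i\le Cz_j$ on $\cM$ for all $j\le i\le t$. Suppose this holds for $t$. Then $B_{z_i}\cap S\subset CQ_i$ for $i\le t$. If epoch $i$ is completed, \eqref{eq:proj} gives
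\[
|\pr Q_{i+1}|\le2^{-kT}C^k|\pr Q_i|<(\kappa/k)^k|\pr Q_i|.
\]
So Lemma~\ref{lem:flag} applies. Telescope its inequality, and use $\frac m2d_{k-m}^\alpha\le h_{Q,W}\le k\,d_0^\alpha$. Since $\|A\|_{z_i,S^i}$ is at most $C$ times the number $d_{k-m}(A)$ defined by $(Q_i,W^i)$, we get
\begin{equation}\label{eq:sum}
\sum_{i=j}^t\|A\|_{z_i,S^i}^\alpha\le C^\alpha\,\frac{2k}m\,\|A\|_{z_j}^\alpha\le10r\,\|A\|_{z_j}^\alpha\qquad(A\in V).
\end{equation}
Now suppose epoch $t$ is completed. Let $M\in\cM$ with $z_j(M)=1$, and put $\varepsilon_i=\|M\|_{z_i,S^i}$ and $b_i=\max\{1,z_i(M)\}$. By \eqref{eq:epoch}, $z_{i+1}-z_i\in nB_{z_i}\cap S^i$. Also $\varepsilon_i\le b_i\min\{1,\varepsilon_i\}\le b_i\varepsilon_i^\alpha$. Hence
\[
b_{i+1}\le b_i+n\varepsilon_i\le b_i(1+n\varepsilon_i^\alpha).
\]
By \eqref{eq:sum}, $z_{t+1}(M)\le\exp(10nr)=C$, which completes the induction.

\emph{Step 3: tameness.} By \eqref{eq:confine}, each round is $K'$-tame with $K'=K_a+r2^r(1+K_a)$. Let $x$ be a point of the walk constructed so far. We estimate the sum \eqref{eq:tame} from $x$ on. The rest of the current round contributes at most $K'\|A\|_x^\alpha$. Let $z$ be the start of the next round, and let $i$ be the epoch of that round. Then $\|A\|_z^\alpha\le(1+K')\|A\|_x^\alpha$ by \eqref{eq:confine}.

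By \eqref{eq:epoch}, the remaining rounds of epoch $i$ contribute at most $nTK'\|A\|_z^\alpha$. A later epoch $i'$ is a walk in $S^{i'}$, so it contributes at most $nTK'\|A\|^\alpha_{z_{i'},S^{i'}}$. By \eqref{eq:sum} and \eqref{eq:epoch}, all later epochs together contribute at most $10rn^2TK'\|A\|_z^\alpha$. So the walk is $K_{a-1}$-tame, with
\[
K_{a-1}=K'+11rn^2TK'(1+K')\le(\log N)^{O(1)}.
\]
Since $w_a/w_{a-1}=N^{9\beta/r}$, Lemma~\ref{lem:tame}(1) shows that all its points are $w_a$-regular. Hence (ii) can be carried out in the next round.

\emph{Step 4: termination.} Suppose that the construction never stops. We then obtain an infinite $K_{a-1}$-tame walk. By Lemma~\ref{lem:tame}(2), it converges to a point of $\cK$. Therefore $|B_{x_t}\cap S|$ converges to a positive number. But this volume is multiplied by at most $\rho^k$ in part (iii) of every round, a contradiction. So the construction stops, and it does so at an $(a-1)$-ready point.
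\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The point $n\deg$ is $w_0$-regular. Proposition~\ref{prop:induction} for $a=0$ produces a $0$-ready point, and there is none. So $\cC$ has uncountably many extremal rays.
\end{proof}

\section{Extremal rays of $\Eff(\cF_\Lambda)$}

We return to the setting of Section~\ref{sec:Heegner} and verify the hypothesis of Theorem~\ref{thm:criterion}. Implied constants now depend only on $n$. For a prime divisor $E$ we put $\hat E=E/\deg E$.

\subsection{Movability via Poincar\'e series}

\begin{proposition}\label{prop:Heegner}
The class $P_{-m,\mu}+2\lambda$ is movable. Consequently, if $E$ is the support of $P_{-m,\mu}$ and $m\ge1/100$, then $\hat E+w\lambda$ is movable for some $w=O(\sqrt\Delta)$.
\end{proposition}

\begin{proof}
Let $l>n+2$ be even. On the affine cone over $\cD_\Lambda$, consider the series $\sum_v\langle v,z\rangle^{-l}$, where $v$ runs over the vectors defining $P_{-m,\mu}$. Since $q(v)$ is fixed, for $z$ in a compact set $|\langle v,z\rangle|$ is comparable to the Euclidean length of $v$, with finitely many exceptions. So the series converges to a meromorphic modular form of weight $l$. It is algebraic because the boundary of $\cF_\Lambda^{BB}$ has codimension at least two.

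Let $P$ be the reduced divisor on $\cD_\Lambda$ underlying $P_{-m,\mu}$. The polar divisor of the form is exactly $lP$. Its zero divisor therefore has class $l(P+\lambda)$ and does not contain $E$. So $P+\lambda\in\cM_E$, and this class clearly lies in every other $\cM_{E'}$. Finally, $P_{-m,\mu}$ equals $P$ or $2P$. The last assertion follows from Lemma~\ref{lem:arith}.
\end{proof}

\subsection{Movability via Hecke correspondences}
Let $p\nmid2\Delta$ be a prime, and let $\cL$ be the set of self-dual lattices in $\Lambda\otimes\QQ_p$. Let $\Gamma_p$ be the group of isometries of $\Lambda[1/p]$ that preserve $\cD_\Lambda$ and act trivially on $\Lambda^\vee[1/p]/\Lambda[1/p]=D(\Lambda)$. The lattice $\Lambda$ is unique in its genus, and $\mathrm O^+(\Lambda)\to\mathrm O(D(\Lambda))$ is surjective \cite[Theorem 1.14.2]{Nik79}. Hence $\Gamma_p$ acts transitively on $\cL$. The stabilizer of $\Lambda_p=\Lambda\otimes\ZZ_p$ is $\Gamma$.

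For $L=g\Lambda_p$ put $\pi_L=\pi\circ g^{-1}\colon\cD_\Lambda\to\cF_\Lambda$. Any finite set of these maps factors through finite morphisms from a common arithmetic quotient of $\cD_\Lambda$. Call $L,L'\in\cL$ \emph{$j$-neighbours} if $L/(L\cap L')\cong\mathbb F_p^j$. For $j=1,2$ and a divisor $A$ on $\cF_\Lambda$, let $T_jA$ be the average of $\pi_L^*A$ over the $j$-neighbours $L$ of $\Lambda_p$. This divisor is $\Gamma$-invariant. The operators $T_j$ preserve $\QQ$-linear equivalence and degrees.

\begin{lemma}\label{lem:relation}
Every $A\in\Pic_\RR(\cF_\Lambda)$ satisfies $A+p\,T_2A=(p+1)\,T_1A$.
\end{lemma}

\begin{proof}
It suffices to treat $A=H_{-m,\mu}$. Then $\pi_L^*A=\sum_v\mathbf 1_L(v)\,v^\perp$, where $v$ runs over the vectors of $\mu+\Lambda[1/p]$ with $q(v)=-m$. So it is enough to prove the corresponding relation among the characteristic functions $\mathbf 1_L$.

Choose a totally isotropic plane in $\Lambda/p\Lambda$, and let $L_0\subset\Lambda_p$ be the preimage of its orthogonal complement. Then $L_0^\vee/L_0$ is a split quadratic space of dimension four over $\mathbb F_p$. The self-dual lattices containing $L_0$ correspond to its totally isotropic planes. These form two rulings of $p+1$ planes each, and every nonzero isotropic vector lies on exactly one plane of each ruling. So the sums of the $\mathbf 1_L$ over the two rulings agree. One ruling consists of $\Lambda_p$ and $p$ of its $2$-neighbours. The other consists of $p+1$ of its $1$-neighbours. Now average over $\mathrm O(\Lambda_p)$, which acts transitively on the $j$-neighbours.
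\end{proof}

We also write $T_j$ for the operator on $\ell^2(\cL)$ that averages over $j$-neighbours. Its norm satisfies
\begin{equation}\label{eq:tempered}
\|T_j\|=O(p^{-n/2})\qquad(j=1,2).
\end{equation}
Indeed, $\ell^2(\cL)$ is the space of spherical vectors in the regular representation of $\mathrm{SO}(\Lambda\otimes\QQ_p)$. So the norm is at most the value of the Harish-Chandra function on the relevant double coset \cite[Theorem 2]{CHH88}. By Macdonald's formula \cite{Mac71}, this value is $O(p^{-n/2})$ for $j=1$ and $O(p^{1-n})$ for $j=2$.

\begin{lemma}\label{lem:orbits}
Let $E$ be a non-Heegner prime divisor, let $Z$ be an irreducible component of $\pi^{-1}(E)$, and let $G_Z$ be the stabilizer of $Z$ in $\Gamma_p$.
\begin{enumerate}
\item The maps $\pi_L$ are unramified along $Z$, and the orbits of $G_Z$ on $\cL$ are finite.
\item The prime divisors $\pi_L(Z)$ and $\pi_{L'}(Z)$ coincide if and only if $L'\in G_ZL$. The ratio $\deg\pi_L(Z)/\#(G_ZL)$ is independent of $L$.
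\end{enumerate}
\end{lemma}

\begin{proof}
(1) A very general point of $Z$ is orthogonal to no nonzero rational vector. So it defines an irreducible Hodge structure of K3 type on $\Lambda_\QQ$, whose endomorphism algebra is a number field \cite{Zar83}. This field is $\QQ$. Otherwise $Z$ would lie in an eigenspace of dimension at most $(n+2)/2$, whereas $\dim Z=n-1$. In particular only $\pm1$ can fix $Z$ pointwise, which gives the first assertion. Moreover, by Zarhin's theorem \cite{Zar83}, the Hodge group is $\mathrm{SO}(\Lambda_\QQ)$.

Pass to a torsion-free subgroup of $\Gamma$, and consider the variation of Hodge structure on the smooth locus of the image of $Z$. Its connected algebraic monodromy group is normal in the derived generic Mumford--Tate group \cite[Theorem 1]{And92}. It is nontrivial because the period map is not constant. So the Zariski closure of $G_Z\cap\Gamma$ contains the simple group $\mathrm{SO}(\Lambda_\QQ)$. The Lie algebra of the closure of $G_Z$ in $\mathrm O(\Lambda\otimes\QQ_p)$ is therefore a nonzero ideal, and this closure is open.

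If the closure is compact, all orbits on $\cL$ are finite. If it is not, then by the theorem of Tits and Prasad \cite{Pra82} it contains the subgroup generated by the unipotent elements, which has finite index. In that case $G_Z$ has finitely many orbits on $\cL=\Gamma_p/\Gamma$. So $\Gamma_pZ$ is the preimage of finitely many prime divisors. It is thus a proper closed $\Gamma_p$-invariant subset of $\cD_\Lambda$. This is impossible, since the closure of $\Gamma_p$ in $\mathrm O(2,n)$ contains the identity component.

(2) The first assertion follows from the definition of $\pi_L$. Let $G_L$ be the stabilizer of $L$ in $G_Z$. Consider the image of $Z$ in the quotient of $\cD_\Lambda$ by the common stabilizer of $L$ and $L'$ in $\Gamma_p$. It maps to $\pi_L(Z)$ with degree $[G_L:G_L\cap G_{L'}]$, and to $\pi_{L'}(Z)$ with degree $[G_{L'}:G_L\cap G_{L'}]$. Both maps preserve the Hodge class. Hence $\deg\pi_L(Z)/\deg\pi_{L'}(Z)=[G_Z:G_L]/[G_Z:G_{L'}]$.
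\end{proof}

\begin{proposition}\label{prop:nonHeegner}
There is a number $w_*=O((\log2\Delta)^{n/2})$ such that $\hat E+w_*\lambda$ is movable for every non-Heegner prime divisor $E$ on $\cF_\Lambda$.
\end{proposition}

\begin{proof}
Let $w_*\ge0$ be minimal such that all these classes are movable. It is finite by Lemma~\ref{lem:cones}(1), and we may assume that it is positive. Choose a rational $w$ with $w_*<w\le2w_*$. For non-Heegner $E$, the class $\hat E+w\lambda$ is rational and interior to $\cM$. So it is represented by an effective $\QQ$-divisor avoiding any given prime divisor.

Fix a non-Heegner $E$, a prime $p\nmid2\Delta$ and $j\in\{1,2\}$. We claim that
\begin{equation}\label{eq:contract}
T_j\hat E+t\lambda\ \text{ is movable for every rational }t\ge\|T_j\|\,w.
\end{equation}
Let $X'$ be an arithmetic quotient through which $\pi$ and the maps $\pi_L$ defining $T_j$ factor. It suffices to represent the pullback of $T_j\hat E+t\lambda$ to $X'$ by an effective $\QQ$-divisor avoiding a given prime divisor $Z'$. Indeed, a general member of a sufficiently divisible linear system then avoids all prime divisors above a given one on $\cF_\Lambda$, and we can push it forward.

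There is nothing to prove unless some $\pi_L^*E$ contains $Z'$. With $Z$ as in Lemma~\ref{lem:orbits}, the divisor $Z'$ is then the image of $g^{-1}Z$ for some $g\in\Gamma_p$. Put $L'=g\Lambda_p$, $O=G_Z\Lambda_p$ and $O'=G_ZL'$. The image of $Z'$ in $\cF_\Lambda$ is the non-Heegner divisor $E'=\pi_{L'}(Z)$. By Lemma~\ref{lem:orbits}, the proportion of the terms $\pi_L^*E$ that contain $Z'$ is
\[
\theta=(T_j\mathbf 1_O)(L'),
\]
and the coefficient of $\hat E'$ in $T_j\hat E$ is $\theta'=\theta\,\#O'/\#O$.

There are now two ways to avoid $Z'$. We can add $w\lambda$ to each term $\pi_L^*\hat E$ containing $Z'$ and move it, which uses $\theta w\lambda$ in total. Or we can move $\theta'(\hat E'+w\lambda)$, which uses $\theta'w\lambda$. The function $T_j\mathbf 1_O$ is constant on $O'$, so
\[
\theta\theta'\,\#O=\theta^2\,\#O'\le\|T_j\mathbf 1_O\|^2\le\|T_j\|^2\,\#O.
\]
Hence $\min\{\theta,\theta'\}\le\|T_j\|$, which proves \eqref{eq:contract}.

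By \eqref{eq:tempered}, one value $t=O(p^{-n/2}w_*)$ works for both $j$ and for all $E$. Lemma~\ref{lem:relation} writes $\hat E$ as a difference of movable classes:
\[
\hat E=(p+1)(T_1\hat E+t\lambda)-\bigl(p\,(T_2\hat E+t\lambda)+t\lambda\bigr).
\]
For $x=n\deg$ and $e=\hat E/n$, this gives $\|e\|_x\le2(p+1)(1+t)$. Since $D_x=\lambda$, Lemma~\ref{lem:legendre}(4) and the minimality of $w_*$ yield
\begin{equation}\label{eq:self}
w_*=O\bigl(p^2(1+p^{-n/2}w_*)^2\bigr)\qquad\text{for every prime }p\nmid2\Delta.
\end{equation}

Put $s=w_*^{2/n}$. If $s=O(\log2\Delta)$ we are done. If $s$ exceeds a suitable constant times $\log2\Delta$, then by Chebyshev's estimate the product of the primes in $(s,2s]$ exceeds $2\Delta$. So one of them does not divide $2\Delta$. For this prime, \eqref{eq:self} reads $w_*=O(w_*^{4/n})$. Since $n\ge5$, we conclude that $w_*=O(1)$.
\end{proof}

\subsection{Proofs of the main results}

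\begin{proof}[Proof of Theorems~\ref{thm:K3} and \ref{thm:general}]
There are finitely many lattices of given rank and discriminant, so we may assume that $\Delta$ is large in terms of $n$. By Lemma~\ref{lem:arith}, $N\sim n\Delta/48$, and fewer than $N/2$ prime divisors support a $P_{-m,\mu}$ with $m<1/100$. By Propositions~\ref{prop:Heegner} and \ref{prop:nonHeegner}, the class $\hat E+N^{2/3}\lambda$ is movable for every other prime divisor $E$. Theorem~\ref{thm:criterion}, with $Y=\cF_\Lambda^{BB}$ and $\delta=1/3$, shows that $\Eff(\cF_\Lambda)$ has uncountably many extremal rays.

By Lemma~\ref{lem:cones}(3), $\Eff(\overline{\cF}_\Lambda)$ maps linearly onto $\Eff(\cF_\Lambda)$. Each extremal ray of the image is the image of an extremal ray. So $\Eff(\overline{\cF}_\Lambda)$ has uncountably many as well. Theorem~\ref{thm:K3} is the case $n=19$, $\Delta=2d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
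Uncountably many extremal rays contain no nonzero rational class, and so they are not spanned by prime divisors. They are movable by Lemma~\ref{lem:cones}(2). They contain no nonzero effective class, since all components of such a divisor would lie on the ray. This proves (1), and (2) follows from it. The pseudoeffective cone of a Mori dream space is polyhedral, which gives (3).
\end{proof}

\end{document}
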